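\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{Cauchon Graphs and Generating Sets for All Prime Ideals in Quantum Matrices}
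\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Casteels showed that paths in a Cauchon graph decide which quantum minors belong to a torus-invariant prime ideal of $\OO_q(\mathcal{M}_{m,n}(\K))$. We extend this criterion to all elements and all prime ideals, whenever $q$ is a square in $\K^*$ and not a root of unity. A single linear isomorphism, given by the dual canonical basis, identifies every prime with a commutative ideal defined by the graph, and it preserves Gr\"obner bases. Over an algebraically closed field we obtain an explicit finite generating set for every primitive ideal. In characteristic zero we also prove Goodearl's conjecture that the prime spectrum is homeomorphic to the Poisson prime spectrum, for quantum matrices, $GL_n$ and $SL_n$.
\end{abstract}

\section{Introduction}

Fix a field $\K$ and a scalar $q\in\K^*$ which is not a root of unity, and write $\A_q=\OO_q(\mathcal{M}_{m,n}(\K))$ for the algebra of quantum matrices. We assume that $q$ has a square root in $\K$.

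By work of Goodearl and Letzter \cite{GL1}, the prime spectrum of $\A_q$ is a finite union of strata, each containing one prime that is invariant under the torus $\HH=(\K^*)^{m+n}$. Cauchon \cite{Cau2} indexed these $\HH$-primes by diagrams. For $q$ transcendental over $\mathbb{Q}$, Launois \cite{Lau} proved that they are generated by quantum minors, and Casteels \cite{Cas1} proved that a minor lies in an $\HH$-prime exactly when the graph of the diagram has no corresponding system of disjoint paths. Casteels \cite{Cas2} later extended this to every field and every non-root of unity, and showed that the minors form a Gr\"obner basis.

Much less is known about the remaining primes, which are described only after localization. Generators for all primitive ideals were found by Goodearl and Lenagan \cite{GLen} for quantum $SL_3$ and $GL_3$. The inclusions between primes in different strata are the subject of a conjecture of Goodearl \cite{G2}, going back to Hodges and Levasseur \cite{HL}. It asserts that the prime spectrum is homeomorphic to the Poisson prime spectrum of the semiclassical limit. Yakimov \cite{Y} constructed an equivariant bijection between symplectic leaves and primitive ideals for semisimple groups. To our knowledge, however, the homeomorphism has been proved for the algebras considered here only in small cases, the largest being $SL_3$ \cite{BG,Fr}.

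Our main result is Theorem~\ref{main}. It gives one linear isomorphism $\Phi$ from the commutative polynomial ring $\K[x_{ij}]$ to $\A_q$ which reduces membership in \emph{any} prime to a commutative test: apply $\Phi^{-1}$, and then evaluate at the commutative path matrix of the Cauchon graph. For a minor and an $\HH$-prime this test is the criterion of \cite{Cas1}. The map $\Phi$ also carries Gr\"obner bases to Gr\"obner bases, so it produces generators for every prime. We derive the following.
\begin{itemize}
\item If $\K$ is algebraically closed, each primitive ideal is generated by minors and by binomials in the dual canonical basis whose leading exponents are at most $2$ (Theorem~\ref{primitive}). The list depends on $q$, $\K$ and the point of the stratum only through its coefficients, and the bound $2$ is sharp.
\item Goodearl's conjecture holds for $m\times n$ matrices, $GL_n$ and $SL_n$ (Corollary~\ref{homeo}).
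\item Each $\HH$-prime has a unique minimal generating set of minors, described by paths (Theorem~\ref{minimal}). This settles a point left open in \cite{Cas1}.
\item The $\HH$-primes of the quantum Grassmannian are generated by Pl\"ucker coordinates (Theorem~\ref{grass}). Launois, Lenagan and Nolan \cite{LLN} proved this for transcendental $q$.
\end{itemize}

The key point is that the central monomials of a stratum act by permuting a localized dual canonical basis, in a way that does not depend on $q$. The model for this is the treatment of quantum affine space in \cite{GL2}, where ordinary monomials serve as the basis.

Finally, several of our tools have appeared before. Cyclic symmetry of the dual canonical basis of the Grassmannian is due to Rhoades \cite{Rh} and Lam \cite{Lam} at $q=1$, and to Li \cite{Li} in the quantum case. Lam also showed that this basis is compatible with classical positroid ideals. Our multiplication rule is an analogue of one of Kimura \cite{Ki}. We give direct proofs of these properties in the form that we need. The chains and pipes of Section~\ref{graphs} come from Oh \cite{Oh} and from Bell, Casteels and Launois \cite{BCL}, and the use of Frobenius splitting to control leading terms comes from Knutson \cite{Kn}.

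\section{Background}

\subsection{Basic Definitions}

\begin{notation}
The following conventions are in force throughout.
\begin{itemize}
\item We fix $m,n\geq2$ and put $N=m+n$ and $[k]=\{1,\dots,k\}$.
\item Elements of $[m]\times[n]$ are called \emph{squares}. Squares and integer matrices are compared entrywise by $\leq$. Unit vectors are written $e_\alpha$. For an integer matrix $M$, the vector of row and column sums is $\deg M\in\Z^{m+n}$, and the sum of all entries is $|M|$.
\item A monomial order $\prec$ on $\mathbb{N}^{m\times n}$ is \emph{diagonal} if $e_{il}+e_{kj}\prec e_{ij}+e_{kl}$ whenever $i<k$ and $j<l$.
\item Our algebras are defined over $\Lambda=\Z[v^{\pm1}]$, where $q$ stands for $v^2$. A subscript $q$ denotes the specialization which sends $v$ to a fixed square root of $q\in\K$. A subscript $1$ denotes the specialization $v\mapsto1$, in $\K$ or in any other field.
\end{itemize}
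\end{notation}

\begin{definition}
The algebra $\A$ has generators $x_{ij}$, $(i,j)\in[m]\times[n]$, and for $i<k$, $j<l$ the relations
\begin{gather*}
x_{ij}x_{il}=qx_{il}x_{ij},\qquad x_{ij}x_{kj}=qx_{kj}x_{ij},\qquad x_{il}x_{kj}=x_{kj}x_{il},\\
x_{ij}x_{kl}-x_{kl}x_{ij}=(q-q^{-1})x_{il}x_{kj}.
\end{gather*}
For $I=\{i_1<\dots<i_k\}$ and $J=\{j_1<\dots<j_k\}$, the \emph{quantum minor} is
\[
[I|J]=\sum_{\sigma\in S_k}(-q)^{\ell(\sigma)}x_{i_1j_{\sigma(1)}}\cdots x_{i_kj_{\sigma(k)}}.
\]
The squares $(i_l,j_l)$ form the \emph{diagonal} of the pair $(I,J)$.
\end{definition}

The algebra $\A$ is graded by $\Z^{m+n}$. It has a ring anti-automorphism $a\mapsto\bar a$, the \emph{bar involution}, which inverts $v$ and fixes all quantum minors. For $M\in\mathbb{N}^{m\times n}$ put
\[
X^M=v^{\kappa(M)}\,\bigl(x_{mn}^{M_{mn}}\cdots x_{1n}^{M_{1n}}\bigr)\cdots\bigl(x_{m1}^{M_{m1}}\cdots x_{11}^{M_{11}}\bigr),
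\]
where $\kappa(M)=\sum M_\alpha M_\beta$, summed over unordered pairs of distinct squares in a common row or column. These elements form a basis of $\A$. The relations show that $\overline{X^M}$ is $X^M$ plus terms of the same degree that are smaller in any diagonal order. By Lusztig's lemma \cite[Lemma 24.2.1]{Lu} there is a unique bar-invariant element
\[
b_M\in X^M+\sum_{M'}v^{-1}\Z[v^{-1}]\,X^{M'},
\]
and only $M'\prec M$ occur in the sum. The $b_M$ form the \emph{dual canonical basis}; compare \cite{Br,Z}.

\begin{definition}
Let $\Phi:\A_1=\K[x_{ij}]\to\A_q$ be the linear isomorphism which sends $b_M$ to $b_M$ for all $M$.
\end{definition}

Fix a diagonal order. The \emph{leading exponent} of a nonzero element is the largest $M$ in its expansion in the $X^M$, or equivalently in the $b_M$. Leading exponents add under multiplication and are preserved by $\Phi$. A subset $G$ of an ideal is a \emph{Gr\"obner basis} if the leading exponent of each nonzero element of the ideal is entrywise at least that of some element of $G$. In that case $G$ generates the ideal as a left ideal and as a right ideal.

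\subsection{Cauchon Diagrams}

A \emph{Cauchon diagram} $\C$ is a black and white colouring of the squares in which no black square has both a white square above it and a white square to its left. Let $W$ be its set of white squares. The \emph{Cauchon graph} has a vertex at the centre of each white square, a source $\mathsf{r}_i$ at the right end of each row and a sink $\mathsf{c}_j$ at the foot of each column. Consecutive vertices of a row are joined by an edge directed left, and those of a column by an edge directed down. This graph is planar.

\begin{definition}
A pair $(I,J)$ is \emph{linked} if there are vertex-disjoint directed paths from $\mathsf{r}_{i_l}$ to $\mathsf{c}_{j_l}$, one for each $l$. An unlinked pair is \emph{critical} if, for every $l$, it becomes linked when $i_l$ and $j_l$ are deleted. We apply the same words to the minor $[I|J]$. The empty pair is linked.
\end{definition}

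Define a skew form $\omega$ on $\Z^W$ by $\omega(e_\alpha,e_\beta)=1$ if $\beta$ is to the right of $\alpha$ in its row or below $\alpha$ in its column, and $\omega(e_\alpha,e_\beta)=0$ if they share no row or column. Let $L\subseteq\Z^W$ be its radical. The quantum torus $\T$ has basis $t^a$, $a\in\Z^W$, with $t^at^{a'}=v^{\omega(a,a')}t^{a+a'}$. Its bar involution fixes each $t^a$. Put $t_\alpha=t^{e_\alpha}$. We regard the group algebra $\K[L]$ as a central subalgebra of both $\T_q$ and $\T_1$.

A path from $\mathsf{r}_i$ to $\mathsf{c}_j$ which turns at $\alpha_1,\dots,\alpha_{2r+1}$ has \emph{weight}
\[
t_{\alpha_1}t_{\alpha_2}^{-1}\cdots t_{\alpha_{2r+1}}=t^{e_{\alpha_1}-e_{\alpha_2}+\dots+e_{\alpha_{2r+1}}}.
\]
The \emph{path matrix} has as its $(i,j)$ entry the sum of these weights. By \cite{Cas1,Cas2}, sending $x_{ij}$ to this entry defines a homomorphism $\pi:\A\to\T$. Moreover $\pi([I|J])$ is the sum of the weights of the vertex-disjoint path systems, the weight of a system being the product of the weights of its paths in the order of their sources. The map $\pi$ respects degrees and commutes with the bar involutions. Cauchon's deleting derivations algorithm recovers each $t_\alpha$ rationally from the path matrix, also at $v=1$.

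For an ideal $\p$ of $\K[L]$ we set
\[
P_q(\C,\p)=\pi_q^{-1}(\p\T_q),\qquad P_1(\C,\p)=\pi_1^{-1}(\p\T_1).
\]

\begin{theorem}[\cite{Cau1,Cau2,GL1,Cas2}]\label{known}
\leavevmode
\begin{enumerate}
\item The map $(\C,\p)\mapsto P_q(\C,\p)$, for $\p$ prime, is a bijection onto the prime spectrum of $\A_q$. Primitive ideals correspond to maximal $\p$, and $\HH$-primes to $\p=0$.
\item The minors in $\ker\pi_q$ are the unlinked ones. They form a Gr\"obner basis for a lexicographic diagonal order, and the leading exponent of a minor is the indicator matrix of its diagonal.
\end{enumerate}
\end{theorem}

\subsection{Grassmannians and Positroids}

The quantum Grassmannian $\R$ is the algebra generated by the maximal minors $\Delta_K$, $K\in\binom{[N]}{m}$, of an $m\times N$ quantum matrix. It is graded by \emph{content}, where $\Delta_K$ has content $e_K=\sum_{i\in K}e_i$. The \emph{length} of a content $\mu$ is $\|\mu\|=\frac1m\sum_i\mu_i$.

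For $c\in[N]$, order $[N]$ by $c<_c\dots<_cN<_c1<_c\dots<_cc-1$. Write $K\leq_cK'$ if $|K\cap U|\leq|K'\cap U|$ for every final segment $U$ of this order. We use three standard facts \cite{KLR,LR}.

First, the products $\Delta_{K_1}\cdots\Delta_{K_d}$ with $K_1\leq_1\dots\leq_1K_d$ form a basis of $\R$, and of the quantum Grassmannian over any field.

Second, write $\ell(A;B)$ for the number of $(a,b)\in A\times B$ with $a>b$. If $|H|=2m-|A|-|B|>m$, then
\begin{equation}\label{young}
\sum_{H=H'\sqcup H''}(-q)^{\ell(A;H')+\ell(H';H'')+\ell(H'';B)}\,\Delta_{A\cup H'}\Delta_{H''\cup B}=0,
\end{equation}
where only terms in which both unions are disjoint and of size $m$ are kept.

Third, give column $j$ the \emph{label} $j$ and row $i$ the label $N+1-i$. Let $\Omega=\{n+1,\dots,N\}$, and let $K(I,J)$ be obtained from $\Omega$ by removing the labels of the rows $I$ and adding $J$. If $a\in\R$ has content $\mu$, length $d$ and $s=\mu_1+\dots+\mu_n$, then $a\Delta_\Omega=q^s\Delta_\Omega a$. Put
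\[
\widehat a=v^{sd}\,a\,\Delta_\Omega^{-d}.
\]
The length zero part of $\R[\Delta_\Omega^{-1}]$ is isomorphic to $\A$, in such a way that $[I|J]=\widehat\Delta_{K(I,J)}$. We have rescaled the usual isomorphism by $x_{ij}\mapsto vx_{ij}$ so that $a\mapsto\widehat a$ commutes with the bar involutions.

A \emph{positroid} $\Pi\subseteq\binom{[N]}{m}$ indexes the nonzero maximal minors of a real matrix of rank $m$ whose maximal minors are nonnegative. It has a $\leq_c$-greatest element $G_c$ for each $c$. The sets $K(I,J)$ with $(I,J)$ linked form a positroid $\Pi(\C)$ \cite{Po}. The next theorem is usually stated with least elements; the two forms are exchanged by $i\mapsto N+1-i$.

\begin{theorem}[\cite{Oh,KLS1,KLS2,Kn}]\label{positroid}
Let $\Pi$ be a positroid. In (2)--(4), take $v=1$ and an algebraically closed field.
\begin{enumerate}
\item $\Pi=\{K: K\leq_cG_c\text{ for all }c\}$.
\item The $\Delta_K$ with $K\notin\Pi$ generate a prime ideal of $\R_1$. It defines a normal projective variety $X_\Pi$, whose dimension is $|W|$ if $\Pi=\Pi(\C)$.
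\item The zero set of $\Delta_{G_c}$ on $X_\Pi$ is a union of varieties $X_{\Pi'}$. If $X_{\Pi'}$ has codimension one in $X_\Pi$, then the $c$ for which $\Delta_{G_c}$ vanishes on $X_{\Pi'}$ form a cyclic interval.
\item Suppose that the characteristic is $p>0$. Let $g\in\A_1$ be the product of the minors $\widehat\Delta_K$, with $K$ a cyclic interval. Let $\Tr$ be the additive map sending $\lambda x^A$ to $\lambda^{1/p}x^{(A+\mathbf1)/p-\mathbf1}$ if this exponent is integral, and to $0$ otherwise; here $\mathbf1$ is the all-ones matrix. Then $\varphi(f)=\Tr(g^{p-1}f)$ is a Frobenius splitting of $\A_1$ which preserves the ideal of $X_\Pi\cap\{\Delta_\Omega\neq0\}$ for every $\Pi$.
\end{enumerate}
\end{theorem}

The last assertion of (3) is read off from the indexing of \cite{KLS1} by bounded affine permutations $f$. There the $c$th extreme element of the positroid records the set $f(\Z_{<c})$, and passing to codimension one composes $f$ with a transposition.

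\section{Chains and Pipes in Cauchon Graphs}\label{graphs}

In this section we show that every central monomial of $\T$ is a Laurent monomial in the images of the minors $\widehat\Delta_{G_c}$. Fix $\C$, and let $\Pi=\Pi(\C)$.

The entrywise maximum of two white squares is white. Hence, for $0\leq a\leq m$ and $0\leq b\leq n$, we can define a \emph{chain} $\alpha_1>\alpha_2>\cdots$ as follows. Let $\alpha_1$ be the largest white square $\leq(a,b)$, and let $\alpha_{l+1}$ be the largest white square $\leq\alpha_l-(1,1)$, stopping when there is none. Put $\delta(a,b)=\sum_le_{\alpha_l}$.

We think of $(a,b)$ as a corner point of the grid. Number the points $(m,0),\dots,(m,n),(m-1,n),\dots,(0,n)$ by $1,\dots,N+1$, and write $\delta_c$ for the value of $\delta$ at point $c$. Thus $\delta_1=\delta_{N+1}=0$. Let $F\subseteq\Z^W$ be the subgroup generated by the $\delta_c$.

\begin{lemma}\label{chain}
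For each $c\in[N]$ we have $\pi(\widehat\Delta_{G_c})=t^{\delta_c}$.
\end{lemma}

\begin{proof}
For $c=1$ both sides are $1$. Otherwise let $(a,b)$ be point $c$. Draw a polygonal line from $(a,b)$ through the centres of $\alpha_1,\alpha_2,\dots$ to the top left corner of the grid.

We claim that this line meets the graph only at the $\alpha_l$. A point $y$ of an edge lies directly right of, or directly below, the centre of some white square $\beta$. If $y$ were interior to a segment of the line, then $\beta$ would be strictly northwest of the lower end of that segment. So the upper end would be a chain square $\geq\beta$. This end is strictly northwest of $y$, which is impossible.

It follows that, for $(i,j)\leq(a,b)$, every path from $\mathsf{r}_i$ to $\mathsf{c}_j$ passes through some $\alpha_l$, and necessarily $\alpha_l\geq(i,j)$. Let $(I^*,J^*)$ be the pair whose diagonal is the chain. In a disjoint path system for this pair, the path belonging to $\alpha_l$ meets one of $\alpha_1,\dots,\alpha_l$. By induction it meets $\alpha_l$, so it turns only there. These paths are indeed disjoint, and so $\pi([I^*|J^*])=t^{\delta_c}$.

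It remains to show that $K^*=K(I^*,J^*)$ is $G_c$. Let $(I,J)$ be linked, let $K=K(I,J)$, and let $\beta_1>\beta_2>\cdots$ be the squares of its diagonal that are $\leq(a,b)$. The paths belonging to $\beta_1,\dots,\beta_l$ meet $l$ different chain squares, so $\beta_l\leq\alpha_l$. Let $\rho_i$ count the $\beta_l$ in rows $>i$, and let $\sigma_j$ count those in columns $\geq j$. Both numbers are largest when $K=K^*$. Apart from segments which contain $K^*$ or are contained in it, the final segments $U$ of $<_c$ are as follows.
\begin{center}
\begin{tabular}{lll}
 & $U$ & bound on $|K\cap U|$\\ \hline
$a=m$ & columns $j,\dots,b$ & $\sigma_j$\\
 & columns $1,\dots,b$ and rows $1,\dots,i$ & $i+\rho_i$\\
$b=n$ & rows $a+1,\dots,m$ and columns $j,\dots,n$ & $m-a+\sigma_j$\\
 & everything except rows $i+1,\dots,a$ & $m-a+i+\rho_i$
\end{tabular}
\end{center}
Each bound is an equality for $K^*$. Hence $K\leq_cK^*$.
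\end{proof}

Next we draw \emph{pipes}. In a white square, join the left side to the bottom and the top to the right side. In a black square, join opposite sides. Each pipe enters the grid at the left or top and leaves at the bottom or right. Index it by the label $c\in[N]$ of the column or row through which it leaves. Let $y_c\in\Z^W$ have entry $1$ where pipe $c$ runs from left to bottom, entry $-1$ where it runs from top to right, and entry $0$ elsewhere. Call $\varepsilon\in\Z^N$ \emph{balanced} if it takes opposite values on the pipes at the two ends of each row and of each column.

\begin{lemma}\label{pipes}
\leavevmode
\begin{enumerate}
\item $y_c=\delta_{c+1}-\delta_c$.
\item A vector $z\in\Z^W$ lies in $L$ if and only if $2z=\sum_c\varepsilon_cy_c$ for a balanced $\varepsilon$.
\item $L\subseteq F$, and $\deg$ is injective on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(i,j)$ is white, then $\delta(i,j)=\delta(i-1,j-1)+e_{ij}$. If it is black, then either all squares to its left or all squares above it are black, and in both cases
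\[
\delta(i,j)+\delta(i-1,j-1)=\delta(i-1,j)+\delta(i,j-1).
\]
Travel along pipe $c$. At each side that it crosses, record the value of $\delta$ at the endpoint on the left hand minus the value at the endpoint on the right hand. This difference starts at $0$, is unchanged by a black square, and changes by the entry of $y_c$ at a white square. It ends at $\delta_{c+1}-\delta_c$, which proves (1).

Given $z\in\Z^W$, extend it by zero to the black squares. Mark each vertical side with the sum of the entries to its right in its row, minus the sum of those to its left. Mark each horizontal side with the sum above it in its column, minus the sum below. If the left, right, upper and lower sides of $\alpha$ have marks $l,r,u,d$, then
\[
l-r=d-u=2z_\alpha,\qquad\text{and}\qquad \omega(e_\alpha,z)=l-d=r-u\ \text{ if $\alpha$ is white.}
\]
The first equations, together with the fact that the two ends of a row or column have opposite marks, determine the marks. The second equations say that $z\in L$ exactly when the marks are constant along pipes. This gives (2), with $\varepsilon_c$ the mark on pipe $c$.

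Let $z\in L$. Two pipes which share a white square have marks of equal parity. So the $y_c$ with $\varepsilon_c$ odd sum to zero, and $z=\sum_c\lfloor\varepsilon_c/2\rfloor y_c\in F$. Finally, each $\varepsilon_c$ is a row or column sum of $z$ up to sign, so $\deg z=0$ forces $z=0$.
\end{proof}

\section{Noncrossing Matchings and the Dual Canonical Basis}

The goal of this section is Theorem~\ref{shift}, which shows that multiplication by $t^{\delta_c}$ takes basis elements to basis elements. We first work in $\R$, where all values of $c$ can be treated alike. For $a,a'\in\R$ of contents $\mu,\nu$, put $a\circ_ca'=v^{-h_c(\mu,\nu)}aa'$, where
\[
h_c(\mu,\nu)=m\|\mu\|\|\nu\|-\mu\cdot\nu+2\sum_{i<c}\bigl(\mu_i\|\nu\|-\|\mu\|\nu_i\bigr).
\]
This product is associative because $h_c$ is bilinear. Since $h_{N+1}=h_1$, we may read $c$ modulo $N$. For a word $T=(K_1,\dots,K_d)$, write $\langle T\rangle_c=\Delta_{K_1}\circ_c\dots\circ_c\Delta_{K_d}$. The word and the monomial are \emph{$c$-standard} if $K_1\leq_c\dots\leq_cK_d$.

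Fix a content $\mu$ of length two, and let $V=\{i:\mu_i=1\}$. Let $\tau$ be a noncrossing perfect matching of $V$, and let $I,J$ be $m$-sets with $e_I+e_J=\mu$. We say that $\tau$ \emph{fits} $(I,J)$ if each arc has one end in $I$ and one in $J$. In that case let $w_c(\tau)$ be the number of arcs whose $<_c$-smaller end is in $J$.

For fixed $c$, each $\tau$ fits exactly one pair $(I_\tau,J_\tau)$ with $w_c=0$. By the usual matching of parentheses, this is a bijection from matchings to $c$-standard pairs. If $\tau$ fits $(I,J)$, then $I\leq_cJ_\tau$ and $J\leq_cJ_\tau$.

The following lemma is a form of the Temperley--Lieb expansion of a product of two minors; compare \cite{FK,RS}.

\begin{lemma}\label{TL}
The part of $\R$ of content $\mu$ has a basis $(E_\tau)$ such that, for all $c$ and all $(I,J)$ of content $\mu$,
\[
\langle I,J\rangle_c=\sum_{\tau\text{ fits }(I,J)}q^{-w_c(\tau)}E_\tau.
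\]
\end{lemma}

\begin{proof}
Replacing $c$ by $c+1$ multiplies both sides by $q^{-1}$ if $c\in I\setminus J$, by $q$ if $c\in J\setminus I$, and by $1$ otherwise. So we may take $c=1$. The equations for standard pairs form a unitriangular system, and we use it to define the basis $E_\tau$.

For the other pairs we use induction on the sum of the elements of $I$. Write $I=\{i_1<\dots<i_m\}$ and $J=\{j_1<\dots<j_m\}$, and take the least $k$ with $i_k>j_k$. Consider \eqref{young} with
\[
A=\{i_1,\dots,i_{k-1}\},\quad H=\{j_1,\dots,j_k,i_k,\dots,i_m\},\quad B=\{j_{k+1},\dots,j_m\}.
\]
One term is a unit multiple of $\Delta_I\Delta_J$, and in all the others the first index set has a smaller sum. The scalar $h_1(e_I,e_J)=|V|/2$ depends only on $\mu$. So it suffices to show that the proposed right hand sides satisfy \eqref{young}.

The choice of $k$ makes $A$ and $B$ disjoint. Hence each element of $I\cap J$ lies in $H$ and in exactly one of $A,B$. It follows that $H$ contains $|V|/2+1$ elements of $V$.

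Fix $\tau$, and choose a shortest arc $a<b$ such that $H$ contains more than half of $V\cap[a,b]$. Such an arc exists, since the outermost arcs partition $V$. By minimality, $H$ contains at most half of $V\cap(a,b)$. Therefore it contains exactly half, and $a,b\in H$.

Exchanging $a$ and $b$ between $H'$ and $H''$ pairs off the terms which $\tau$ fits. Passing from $a\in H'$ to $b\in H'$ raises $w_1(\tau)$ by one, and it raises the exponent of $-q$ by
\[
1+|H\cap(a,b)|-|(A\cup B)\cap(a,b)|=1.
\]
Thus the coefficient of $E_\tau$ is zero.
\end{proof}

Inverting the unitriangular system gives
\begin{equation}\label{inverse}
E_\tau\in\langle I_\tau,J_\tau\rangle_c+\sum_{I'\leq_cJ',\ J'>_cJ_\tau}v^{-1}\Z[v^{-1}]\,\langle I',J'\rangle_c.
\end{equation}

\begin{lemma}\label{straighten}
Fix $c$ and a total order refining $\leq_c$. Compare words of equal length by the last letter in which they differ.
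\begin{enumerate}
\item A monomial $\langle T\rangle_c$ which is not $c$-standard is a $v^{-1}\Z[v^{-1}]$-combination of larger $c$-standard monomials. The $c$-standard monomials form a basis of $\R$.
\item If $\mathcal{U}$ is upward closed for $\leq_c$, then the $c$-standard monomials with last letter in $\mathcal{U}$ span the ideal generated by $\{\Delta_K:K\in\mathcal{U}\}$. This set also generates it as a left ideal and as a right ideal.
\item If $a$ is a polynomial in the $\Delta_K$ with $K\leq_cG$, then $\overline{a\circ_c\Delta_G}\equiv\bar a\circ_c\Delta_G$ modulo the ideal generated by the $\Delta_K$ with $K>_cG$.
\item If $T$ is $c$-standard, then $\overline{\langle T\rangle_c}-\langle T\rangle_c$ is a combination of larger $c$-standard monomials.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $I\not\leq_cJ$. By Lemma~\ref{TL} and \eqref{inverse}, $\langle I,J\rangle_c$ is a $v^{-1}\Z[v^{-1}]$-combination of standard pairs $\langle I',J'\rangle_c$ with $J'\geq_cI$ and $J'>_cJ$. Apply this repeatedly to adjacent letters. Each step increases the word, so the process ends. The standard monomials therefore span $\R$. Their number in each length is independent of $c$, so they form a basis. This proves (1).

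The process preserves the property of having a letter in $\mathcal{U}$. This proves (2), except for the claim about right ideals, which follows by applying the bar involution.

Let $K\leq_cG$. Using Lemma~\ref{TL} for the pair $(G,K)$, we find that
\[
\overline{\langle K,G\rangle_c}=q^{|K\setminus G|}\langle G,K\rangle_c=\sum_{\tau\text{ fits }(K,G)}q^{w_c(\tau)}E_\tau.
\]
The terms with $w_c(\tau)>0$ have $J_\tau>_cG$. Hence
\[
\Delta_G\Delta_K\equiv q^{-h_c(e_K,e_G)}\Delta_K\Delta_G
\]
modulo the ideal in (3). Now (3) follows from the bilinearity of $h_c$.

Finally, write $T=(T',G)$. By (3), $\overline{\langle T\rangle_c}\equiv\overline{\langle T'\rangle_c}\circ_c\Delta_G$. So (4) follows from (1) and (2) by induction on the length.
\end{proof}

Let $\LL_c$ be the $\Z[v^{-1}]$-span of the $c$-standard monomials. By Lemma~\ref{straighten}(1), it is closed under $\circ_c$.

\begin{lemma}\label{cyclic}
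The lattice $\LL=\LL_c$ is independent of $c$. So is the basis of $\LL/v^{-1}\LL$ given by the $c$-standard monomials.
\end{lemma}

\begin{proof}
For a word $T$, let $\iota(T)$ count the pairs $k<l$ with $c\notin K_k$ and $c\in K_l$. We claim that $q^{\iota(T)}\langle T\rangle_c$ lies in $\LL_c$, and that modulo $v^{-1}\LL_c$ it is zero or a $c$-standard monomial.

For $\iota(T)=0$ this is Lemma~\ref{straighten}(1). Otherwise $T$ has adjacent letters $I,J$ with $c\notin I$ and $c\in J$, and
\[
q\langle I,J\rangle_c=\langle I,J\rangle_{c+1}=\sum_\tau q^{-w_{c+1}(\tau)}E_\tau.
\]
At most one $\tau$ has $w_{c+1}(\tau)=0$. By \eqref{inverse}, the sum is a $\Z[v^{-1}]$-combination of $c$-standard pairs $\langle I',J'\rangle_c$. At most one coefficient has a nonzero constant term, and that term is $1$. Since $c$ is least for $<_c$, each such pair has $c\in I'$ and $c\notin J'$. Substituting it for $(I,J)$ lowers $\iota$ by one, and the claim follows by induction.

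If $T$ is $(c+1)$-standard, the letters containing $c$ come last, so $\langle T\rangle_{c+1}=q^{\iota(T)}\langle T\rangle_c$. Thus $\LL_{c+1}\subseteq\LL_c$ for every $c$ modulo $N$, and all the lattices are equal. The claim now shows that one basis of $\LL/v^{-1}\LL$ is contained in the other, so they coincide.
\end{proof}

Let $\I(c,G)$ be the ideal generated by the $\Delta_K$ with $K\not\leq_cG$.

\begin{lemma}\label{basis}
There is a basis $\B$ of $\R$, consisting of homogeneous bar-invariant elements and containing every $\Delta_K$, with the following properties. For each $c$ it can be indexed as $\{b^c_T\}$ by the $c$-standard words so that
\begin{enumerate}
\item $b^c_T\in\langle T\rangle_c+v^{-1}\LL$;
\item $\I(c,G)$ is spanned by the $b^c_T$ for which $T$ has last letter $\not\leq_cG$;
\item for all other $T$, we have $b^c_T\circ_c\Delta_G\equiv b^c_{(T,G)}$ modulo $\I(c,G)$.
\end{enumerate}
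\end{lemma}

\begin{proof}
Lemma~\ref{straighten}(4) and Lusztig's lemma give a bar-invariant element $b^c_T$ satisfying (1), equal to $\langle T\rangle_c$ plus larger standard monomials. These elements form a $\Z[v^{-1}]$-basis of $\LL$. Consequently a bar-invariant element of $v^{-1}\LL$ is zero. By this uniqueness and Lemma~\ref{cyclic}, the resulting basis depends neither on $c$ nor on the total order.

Choosing a total order in which $\{K:K\leq_cG\}$ is an initial segment gives (2).

The images of the remaining basis elements form a bar-invariant basis of $\R/\I(c,G)$, so the same uniqueness holds in this quotient. There both sides of (3) are bar-invariant, by Lemma~\ref{straighten}(3). Both are congruent to $\langle T,G\rangle_c$ modulo the image of $v^{-1}\LL$. Hence they are equal.
\end{proof}

For a positroid $\Pi$, let $Q_\Pi$ be the ideal generated by the $\Delta_K$ with $K\notin\Pi$. Theorem~\ref{positroid}(1) gives $Q_\Pi=\sum_c\I(c,G_c)$. Thus $Q_\Pi$ is spanned by a subset of $\B$. This has an immediate application, which does not require a square root of $q$ in $\K$.

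\begin{theorem}\label{grass}
Over any field, and for any $q$ that is not a root of unity, each torus-invariant prime of the quantum Grassmannian is generated as a left or right ideal by the Pl\"ucker coordinates that it contains.
\end{theorem}

\begin{proof}
By Lemma~\ref{basis}(3), right multiplication by $\Delta_{G_1}$ sends the elements of $\B\setminus Q_\Pi$ to distinct elements of $\B$, up to powers of $v$ and modulo $Q_\Pi$. None of the resulting elements lies in $Q_\Pi$, because the quotient is a domain at $v=1$. Hence this multiplication is injective on $\R/Q_\Pi$ under every specialization. Injectivity can be tested after adjoining $q^{1/2}$ to the field.

The map $\Delta_K\mapsto\Delta_{N+1-K}$ extends to an anti-automorphism of $\R$, and $K\mapsto N+1-K$ preserves the class of positroids. So left multiplication by $\Delta_\gamma$ is also injective, where $\gamma$ is the $\leq_1$-least element of $\Pi$.

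Let $P$ be an invariant prime other than the ideal generated by all the $\Delta_K$. Two facts are proved in \cite[Theorem 1.2 and Section 7]{LLN} for every non-root of unity. The coordinates outside $P$ are indexed by a positroid $\Pi$. Also, $P$ and $Q_\Pi$ agree after factoring out the $\Delta_K$ with $K\not\geq_1\gamma$ and inverting the normal element $\Delta_\gamma$. Thus each $a\in P$ satisfies $\Delta_\gamma^ra\in Q_\Pi$ for some $r$, and so $P=Q_\Pi$. One-sided generation follows from Lemma~\ref{straighten}(2).
\end{proof}

We now return to quantum matrices.

\begin{lemma}\label{dehom}
We have $\{\widehat b:b\in\B\}=\{b_M\}$. In particular, $\Phi$ sends each minor to the corresponding quantum minor.
\end{lemma}

\begin{proof}
Since $\I(1,\Omega)=0$, the map $b\mapsto b\circ_1\Delta_\Omega$ sends $\B$ into itself. It does not change $\widehat b$. Hence $\widehat\B$ is a bar-invariant basis of $\A$, and its $\Z[v^{-1}]$-span is $\widehat\LL$.

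We claim that every $X^M$ lies in $\widehat\B+v^{-1}\widehat\LL$. The same is then true of $b_M$, so $b_M\in\widehat\B$ by bar invariance, and the two bases agree.

We use induction on the last nonzero column $j$ of $M$, the case $M=0$ being clear. Write $M=M'+M''$, where $M'$ is the part in column $j$. Put
\[
r=|M'|,\qquad s=|M''|,\qquad \rho=\sum_iM'_{ij}\sum_lM''_{il}.
\]
Then $X^M=v^\rho X^{M'}X^{M''}$.

The sets $H_i=K(\{i\},\{j\})$ satisfy $H_1\leq_j\dots\leq_jH_m\leq_jK$ for every $m$-set $K\subseteq[j-1]\cup\Omega$. Let $T'$ be the $j$-standard word with $M_{ij}$ letters $H_i$, and let $u=\langle T'\rangle_j$. This is the only $j$-standard monomial of its content, so it is bar-invariant. Therefore $\widehat u=X^{M'}$.

By induction, $X^{M''}=\widehat a$ for a homogeneous element $a\in\langle T''\rangle_j+v^{-1}\LL$ of some length $d$, where $T''$ is $j$-standard with letters contained in $[j-1]\cup\Omega$. The definitions give
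\[
\widehat{ua}=v^{r(d-s)}\,\widehat u\,\widehat a,\qquad u\circ_ja=v^{\rho-r(d-s)}ua.
\]
So $X^M=\widehat{u\circ_ja}$. Since $u\circ_ja\in\langle T',T''\rangle_j+v^{-1}\LL$ and the word $(T',T'')$ is $j$-standard, the claim follows.
\end{proof}

Fix $\C$ again. Let $\SSS$ be the set of $M\in\mathbb{N}^{m\times n}$ whose support does not contain the diagonal of any unlinked pair. For $f\in\Z^W$, let $S_f$ be the linear map $t^a\mapsto t^{a+f}$ on $\T$.

\begin{theorem}\label{shift}
\leavevmode
\begin{enumerate}
\item The kernels of $\pi$, $\pi_q$ and $\pi_1$ are spanned by the $b_M$ with $M\notin\SSS$.
\item For each $c$ and each $M\in\SSS$ there is an $M'\in\SSS$ with $S_{\delta_c}\pi(b_M)=\pi(b_{M'})$.
\end{enumerate}
\end{theorem}

\begin{proof}
The unlinked minors generate the ideal $\widehat Q_{\Pi(\C)}\subseteq\ker\pi$. By Lemma~\ref{dehom}, this ideal is spanned by some of the $b_M$. By Theorem~\ref{known}(2) it specializes to $\ker\pi_q$, and these $M$ are exactly the ones outside $\SSS$. This proves (1) for $\pi_q$, and hence for $\pi$.

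At $v=1$ we may assume that the field is algebraically closed. The ideal is then prime of dimension $|W|$, by Theorem~\ref{positroid}(2). The image of $\pi_1$ also has dimension $|W|$, as its field of fractions contains every $t_\alpha$. So the ideal equals $\ker\pi_1$.

For (2), write $b_M=\widehat b$ with $b\in\B$. Then $b\notin\I(c,G_c)$, so Lemmas~\ref{basis}(3) and~\ref{chain} give
\[
\pi(b_M)\,t^{\delta_c}=v^k\pi(b_{M'})
\]
for some $k$ and $M'$. The left side is nonzero, so $M'\in\SSS$. Applying the bar involution gives $t^{\delta_c}\pi(b_M)=v^{-k}\pi(b_{M'})$. Hence $\omega(a,\delta_c)=k$ for every $t^a$ that occurs in $\pi(b_M)$, and (2) follows.
\end{proof}

\section{Finding Generators of Prime Ideals}

We can now prove our main result.

\begin{theorem}\label{main}
For every Cauchon diagram $\C$ and every ideal $\p$ of $\K[L]$,
\[
\Phi\bigl(P_1(\C,\p)\bigr)=P_q(\C,\p).
\]
In particular, the following hold for every prime $P=P_q(\C,\p)$ of $\A_q$.
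\begin{enumerate}
\item An element $a\in\A_q$ lies in $P$ if and only if the polynomial $\Phi^{-1}(a)$, evaluated at the commutative path matrix of $\C$, lies in $\p\T_1$.
\item If $G$ is a Gr\"obner basis of $P_1(\C,\p)$ for a diagonal order, then $\Phi(G)$ is a Gr\"obner basis of $P$. It therefore generates $P$ as a left or right ideal.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the set
\[
\widetilde\B=\{S_f\pi(b_M):f\in F,\ M\in\SSS\}\subseteq\T.
\]
By Theorem~\ref{shift}(2), any finite subset of $\widetilde\B$ is moved into $\{\pi(b_M):M\in\SSS\}$ by a suitable shift. By Theorem~\ref{shift}(1), the elements of $\widetilde\B$ therefore stay linearly independent in both $\T_q$ and $\T_1$. Let $\D_q$ and $\D_1$ be their spans, and let $\Psi:\D_1\to\D_q$ be the linear isomorphism matching these bases. Theorem~\ref{shift}(1) gives $\Psi\pi_1=\pi_q\Phi$.

If $z\in L$, then $S_z$ is multiplication by $t^z$. Since $L\subseteq F$ by Lemma~\ref{pipes}, this multiplication permutes $\widetilde\B$. Thus $\D_q$ and $\D_1$ are graded $\K[L]$-modules and $\Psi$ is $\K[L]$-linear. In particular, $\Psi(\p\D_1)=\p\D_q$.

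Since $\deg$ is injective on $L$, every nonzero homogeneous element of $\K[L]$ is a unit. So every graded $\K[L]$-module is free. Applying this to $\T_q/\D_q$ shows that $\D_q$ is a direct summand of $\T_q$, and therefore $\p\T_q\cap\D_q=\p\D_q$. The same holds at $v=1$. Hence
\[
\Phi\bigl(P_1(\C,\p)\bigr)=\Phi\bigl(\pi_1^{-1}(\p\D_1)\bigr)=\pi_q^{-1}(\p\D_q)=P_q(\C,\p).
\]
Part (1) restates this equality. Part (2) follows because $\Phi$ preserves leading exponents.
\end{proof}

The algebras $\A_1$ and $\T_1$ carry the Poisson bracket obtained by specializing $(ab-ba)/(q-1)$, and $\pi_1$ preserves it.

\begin{corollary}\label{homeo}
Let $\K$ be algebraically closed of characteristic zero. Then $P\mapsto\Phi(P)$ is an $\HH$-equivariant homeomorphism from the Poisson prime spectrum of $\A_1$ onto the prime spectrum of $\A_q$. It matches Poisson primitive ideals with primitive ideals. It induces homeomorphisms of the same kind for $\OO_q(GL_n)$ and $\OO_q(SL_n)$.
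\end{corollary}

\begin{proof}
We first check that the Poisson primes are exactly the $P_1(\C,\p)$ with $\p$ prime. These ideals are Poisson, and they are prime because $L$ is a direct summand of $\Z^W$.

Conversely, let $P$ be a Poisson prime. Its homogeneous elements span an $\HH$-invariant Poisson prime $P_0$. The number of invariant Poisson primes is the number of Cauchon diagrams \cite{BGY,GLL}. This is proved there over $\mathbb{C}$, and it carries over to $\K$ because any finite set of ideals is defined over a countable algebraically closed subfield. The ideals $P_1(\C,0)$ are distinct by Theorems~\ref{known} and~\ref{main}. Hence $P_0=P_1(\C,0)$ for some $\C$.

Invert all nonzero homogeneous elements of $\A_1/P_0$. The resulting ring contains $\T_1$, and $P$ extends to a Poisson prime of it. The intersection of this prime with $\T_1$ is a Poisson prime of a Poisson torus. In characteristic zero it is therefore generated by its intersection $\p$ with the Poisson centre $\K[L]$. So $P=P_1(\C,\p)$.

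Theorems~\ref{known}(1) and~\ref{main} now show that $\Phi$ gives a bijection of spectra. In either spectrum, the closed sets are the sets $\{P:P\supseteq Y\}$ for subsets $Y$ of the algebra. Since $\Phi$ is a bijection between the algebras, we have a homeomorphism. It is equivariant because $\Phi$ preserves degrees. The primitive and the Poisson primitive ideals are the locally closed points \cite{GL1,G1}, so they correspond.

For $m=n$ we have $\Phi(\det)=\det_q$ and $\Phi(1)=1$. Thus $\Phi$ matches the primes not containing the determinant, and also the primes containing the determinant minus one. These are the spectra for $GL_n$ and $SL_n$.
\end{proof}

We turn to explicit generators, beginning with $\HH$-primes. The critical minors form the minimal Gr\"obner basis that comes out of \cite{Cas2}, and we show that none of them is redundant as a generator. The argument resembles that of Gao and Yong \cite{GY} for matrix Schubert varieties. It does not use a square root of $q$.

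\begin{theorem}\label{minimal}
The critical minors generate $\J=P_q(\C,0)$ as a left or right ideal. Every set of minors which generates $\J$ as a two-sided ideal contains all of them, and no generating set of $\J$ has fewer elements.
\end{theorem}

\begin{proof}
The diagonal of an unlinked pair contains the diagonal of a critical pair. So the critical minors form a Gr\"obner basis, by Theorem~\ref{known}(2).

Let $\mathfrak m$ be the ideal generated by the $x_{ij}$. Any generating set of $\J$ spans $\J/(\mathfrak m\J+\J\mathfrak m)$, and distinct minors have distinct degrees. It therefore suffices to show that a critical minor $[I|J]$ is not in $\mathfrak m\J+\J\mathfrak m$.

If it were, then by comparing degrees it would be a sum of terms $a[I'|J']a'$. Here $[I'|J']$ is a smaller unlinked minor, and all factors lie in the subalgebra generated by the $x_{ij}$ with $(i,j)\in I\times J$. This subalgebra has a character sending $x_{i_kj_l}$ to $1$ if $k=l$ and to $0$ otherwise. The character sends $[I|J]$ to $1$. It kills $[I'|J']$ unless the diagonal of $(I',J')$ is part of that of $(I,J)$, in which case $(I',J')$ would be linked. This is a contradiction.
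\end{proof}

For a character $\chi:L\to\K^*$, let $\p_\chi$ be the ideal generated by the elements $t^z-\chi(z)$. When $\K$ is algebraically closed, the $P_q(\C,\p_\chi)$ are all the primitive ideals. For $M\in\SSS$ and $z\in L$, we say that $z\cdot M$ is \emph{defined}, with value $M'$, if $M'\in\SSS$ and
\[
\pi(b_{M'})=t^z\pi(b_M).
\]
By the linear independence of $\widetilde\B$, this can be tested on the commutative path matrix over any field. Before treating the general case we give an example.

\begin{example}\label{ex}
Let $\C$ be the $4\times3$ diagram
\[
\begin{array}{ccc}
\square&\blacksquare&\blacksquare\\
\square&\square&\blacksquare\\
\square&\square&\blacksquare\\
\blacksquare&\square&\square
\end{array}
\]
The critical minors are the five generators in black squares, and $\pi_1(\A_1)$ is a polynomial ring in the other seven. The lattice $L$ is generated by $z=e_{21}+e_{22}+e_{32}-e_{31}+2e_{43}$. At $v=1$ we have, in lowest terms,
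\[
t^z=\frac{x_{22}\,[23|12]\,x_{43}^2}{x_{31}}.
\]
By Theorem~\ref{main}, the ideals $P_q(\C,\p_\chi)$ are therefore
\[
\bigl\langle x_{12},\ x_{13},\ x_{23},\ x_{33},\ x_{41},\ \ x_{22}[23|12]x_{43}^2-\lambda x_{31}\bigr\rangle,\qquad\lambda\in\K^*.
\]
Whenever $M'=(kz)\cdot M$ with $k>0$, we have $|M'|>|M|$ and $M'_{43}\geq2$. So exponents equal to $2$ cannot be avoided.
\end{example}

The next lemma shows that larger leading exponents are never needed. Choose a total group order on $\Z^{m+n}$ which first compares sums of coordinates, and write $z\prec0$ if $\deg z$ is negative in it. Choose a diagonal order which first compares degrees in this way. Then $z\cdot M\prec M$ exactly when $z\prec0$. Let $M^{(k)}$ be the matrix with entries $\min(M_\alpha,k)$. If $M\in\SSS$, then $M^{(k)}\in\SSS$.

\begin{lemma}\label{bound}
If $z\cdot M$ is defined for some $z\prec0$, then $z'\cdot M^{(2)}$ is defined for some $z'\prec0$.
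\end{lemma}

\begin{proof}
Work at $v=1$, over an algebraically closed field whose characteristic $p$ exceeds all entries of $M$. Put $\OO=\pi_1(\A_1)$. This is the coordinate ring of an affine open subset of $X_{\Pi(\C)}$, so it is normal. For a prime divisor $D$, write $\ord_D$ for its valuation, which we also apply to polynomials through $\pi_1$. The linear independence of $\widetilde\B$ gives the following criterion.
\begin{itemize}
\item[$(*)$] If $f\in\A_1$ has leading exponent $A\in\SSS$ and $t^z\pi_1(f)\in\OO$, then $z\cdot A$ is defined.
\end{itemize}

\emph{Step 1: orders of vanishing.} Call $D$ a \emph{boundary divisor} if some $t^{\delta_c}$ vanishes on it. By Theorem~\ref{positroid}(3), a boundary divisor is a positroid variety in our affine chart.

By Lemma~\ref{straighten}(2), the ideal generated by $\Delta_{G_c}$ and $\I(c,G_c)$ is the intersection of the $\I(c,K)$ with $K<_cG_c$. These are the ideals of cyclically shifted Schubert varieties, which are positroid varieties. So the ideal $t^{\delta_c}\OO$ is preserved by the splitting $\varphi$ of Theorem~\ref{positroid}(4), and is therefore radical. Thus $\ord_D(t^{\delta_c})\in\{0,1\}$.

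By Theorem~\ref{positroid}(3), the value $1$ occurs on a cyclic interval of $c$. Now Lemma~\ref{pipes}(1) shows that for each $D$ there are indices $a,b$, possibly equal, such that
\begin{equation}\label{order}
\ord_D(t^z)=\tfrac12(\varepsilon_a-\varepsilon_b)\qquad\text{whenever }z=\tfrac12\sum_c\varepsilon_cy_c\in L.
\end{equation}
This order is zero unless $D$ is a boundary divisor.

\emph{Step 2: we may assume that $\ord_D(t^z)\geq-2$ for all $D$.} Write $2z=\sum_c\varepsilon_cy_c$ with $\varepsilon$ balanced, and suppose that $k=\max_c|\varepsilon_c|\geq3$. Put $\varepsilon'_c=\pm2$ where $\varepsilon_c=\pm k$, and $\varepsilon'_c=0$ elsewhere. Put $\varepsilon''=\varepsilon-\varepsilon'$. Both vectors are balanced and have a smaller maximum. By Lemma~\ref{pipes}(2), they give a decomposition $z=z'+z''$ in $L$.

In \eqref{order}, the difference $\varepsilon_a-\varepsilon_b$ is even. So if $\varepsilon_a\geq\varepsilon_b$, then $\varepsilon'_a\geq\varepsilon'_b$ and $\varepsilon''_a\geq\varepsilon''_b$. It follows that $\ord_D(t^{z'})$ and $\ord_D(t^{z''})$ both lie between $0$ and $\ord_D(t^z)$. By normality and $(*)$, both $z'\cdot M$ and $z''\cdot M$ are defined. At least one of $z',z''$ is $\prec0$. Repeating this, we reach $k\leq2$, and then \eqref{order} gives the bound.

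\emph{Step 3: truncating $M$.} The diagonals of the nontrivial factors of $g$ partition the grid, so $g$ has leading exponent $\mathbf1$. Hence if $f$ has leading exponent $pA$, then $\varphi(f)$ has leading exponent $A$.

Let $D$ be a boundary divisor. Then $\varphi$ acts on the local ring of $D$, preserves its maximal ideal and satisfies $\varphi(u^pf)=u\varphi(f)$. Therefore $\ord_D\varphi(f)\geq\frac1p\ord_Df$. Multiplying by a monomial before applying $\varphi$, we obtain the following.
\begin{itemize}
\item[$(**)$] If the leading exponent of $f$ is entrywise at most $pA$, then there is an $f'$ with leading exponent $A$ such that $\ord_Df'\geq\frac1p\ord_Df$ for all boundary divisors $D$.
\end{itemize}

Put $r_D=-\ord_D(t^z)$. Then $r_D\leq2$ and $\ord_Db_M\geq r_D$. Apply $(**)$ to $b_M$ with $A=M^{(1)}$. We obtain $f_1$, with leading exponent $M^{(1)}$, such that $\ord_Df_1\geq1$ whenever $r_D\geq1$.

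The product $f_1^{p-1}b_M$ has leading exponent $(p-1)M^{(1)}+M\leq pM^{(2)}$. A second application of $(**)$ gives $f_2$, with leading exponent $M^{(2)}$, such that
\[
\ord_Df_2\geq\left\lceil\frac{p-1+r_D}{p}\right\rceil=r_D\qquad\text{whenever }r_D\in\{1,2\}.
\]
By normality, $t^z\pi_1(f_2)\in\OO$. So $z\cdot M^{(2)}$ is defined, by $(*)$.
\end{proof}

\begin{theorem}\label{primitive}
Let $\C$ be a Cauchon diagram and $\chi:L\to\K^*$ a character. Then $P_q(\C,\p_\chi)$ is generated, as a left or right ideal, by the critical minors of $\C$ together with the finitely many binomials
\[
b_{z\cdot M}-\chi(z)\,b_M,
\]
where $M\in\SSS$ has all entries in $\{0,1,2\}$, and $z\in L$ is such that $z\cdot M$ is defined and $|z\cdot M|\leq|M|$. The triples $(M,z,z\cdot M)$ depend only on $\C$. If $\K$ is algebraically closed, this gives generators for every primitive ideal of $\A_q$.
\end{theorem}

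\begin{proof}
The image of such a binomial under $\pi_q$ is $(t^z-\chi(z))\pi_q(b_M)$, so all the listed elements lie in the ideal. The list is finite because $M$ and $z\cdot M$ determine $z$. We show that its nonzero elements form a Gr\"obner basis for the order chosen before Lemma~\ref{bound}.

Let $a$ be a nonzero element of the ideal, with leading exponent $M$. If $M\notin\SSS$, then $M$ is entrywise at least the leading exponent of a critical minor.

Suppose that $M\in\SSS$. By the proof of Theorem~\ref{main}, $\pi_q(a)\in\p_\chi\D_q$. The module $\D_q$ is the direct sum of the spans of the $L$-orbits in $\widetilde\B$, and each summand is free of rank one over $\K[L]$. So $\pi_q(b_M)$ cannot be the only term of $\pi_q(a)$ in its orbit. Hence $z\cdot M$ is defined for some $z\prec0$. By Lemma~\ref{bound}, $z'\cdot M^{(2)}$ is defined for some $z'\prec0$. The corresponding binomial is on our list, and its leading exponent is $M^{(2)}\leq M$.
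\end{proof}

\section{Concluding Remarks}

For a general prime, the Gr\"obner basis required in Theorem~\ref{main}(2) is found by ordinary elimination, since $P_1(\C,\p)$ is the kernel of a map between finitely generated commutative algebras. The only noncommutative work left is to apply $\Phi$, which is a triangular change of basis in each degree and is the same for all primes.

For the primitive ideals of Theorem~\ref{primitive} no elimination is needed, and generators of degree at most $2mn$ suffice. Example~\ref{ex} shows that the set $\{0,1,2\}$ in that theorem cannot be replaced by $\{0,1\}$. The list is usually redundant, and we have determined minimal generating sets only for $\HH$-primes. Our arguments are specific to type $A$, so they leave the homeomorphism conjecture open for the other semisimple groups.

\end{document}
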